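# ERGODIC THEORY FOR SDES WITH NONDETERMINISTIC GAUSSIAN MEMORY

Claude

*Autonomous unpublished manuscript*

Hairer and Ohashi proved that a dissipative elliptic SDE driven by fractional Brownian motion has exactly one adapted stationary solution. We prove this for Gaussian noise whose spectral density satisfies Krein's condition of nondeterminism, subject to a mild restriction at high frequencies. No decay of correlations is assumed. The noise may be rough and may contain an independent non-Gaussian component. An equation on the circle shows that Krein's condition is the threshold for uniqueness.

The strong Feller property fails in this generality. We replace it by an abstract result on switching between two stationary solutions, whose hypothesis is verified by a control argument.

*AMS subject classifications.* 60H10, 60G10, 60G15, 37H05.

## 1. Introduction

When the noise driving a differential equation has a memory of its own, it is not clear that the long-time statistics of the solution forget the initial state. Consider

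$$dx_t=f(x_t)\,dt+\sigma(x_t)\,d\xi_t,\qquad x_t\in\mathbf R^d,\tag{1.1}$$

where $\xi$ is a *noise*: a continuous $\mathbf R^d$-valued process indexed by $\mathbf R$, with stationary increments and $\xi_0=0$. A solution $(x,\xi)$ is *stationary* if its law is invariant under time shifts. It is then *adapted* if $x_0$ and $\xi$ are conditionally independent given the past $\mathcal P=\sigma(\xi_t:t\le0)$. Uniqueness always refers to the law of $(x,\xi)$.

Hairer and Ohashi [11], building on the additive case [9], obtained existence and uniqueness of an adapted stationary solution when $\xi$ is a fractional Brownian motion (fBm) with $H>1/2$. Their theorem has been extended to hypoelliptic equations with $H>1/3$ [12] and to singular drifts [16], and rates of convergence were obtained in [4, 6]. These works all concern fBm. For other Gaussian noises, Panloup and Richard [17] treat additive equations whose drift has no repulsive region, under pointwise bounds on a moving average kernel. In discrete time, Hairer [10] identifies the spectral measures to which criteria like that of [11] apply, and Varvenne [20] constructs couplings under decay assumptions on the kernel and its inverse.

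Our aim is to find what the theorem of [11] really requires of the noise. We make two assumptions on $\xi$, of which the first serves to give a meaning to (1.1).

**(N1)** *Path regularity.* For some $\gamma\in(0,1)$, the piecewise linear interpolations of $\xi$ on each compact interval converge in probability in the $\gamma$-Hölder rough path metric as the mesh tends to $0$. The limit satisfies $\mathbf E\log(1+\|\boldsymbol\xi\|_{\gamma,[0,1]})<\infty$.

This holds for Gaussian noises with $\mathbf E|\xi_t|^2=O(|t|^{2H})$ near $0$ for some $H>1/2$, in which case (1.1) is a Young equation. It also holds for fBm with $H>1/4$ and for many other Gaussian processes [7, Chapter 15].

**(N2)** *Nondeterminism.* One has $\xi=G+Z$ for independent noises $G$ and $Z$. The components of $G$ are i.i.d. centered Gaussian processes with
$$\mathbf E|G^i_t|^2=\int|e^{i\lambda t}-1|^2\lambda^{-2}\,\nu(d\lambda).$$
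The density $S$ of the absolutely continuous part of the even measure $\nu$ satisfies
$$\log(1/S)\le\omega_0+\omega_1,\tag{1.2}$$
where $\omega_0\ge0$ is Lipschitz, $\int\omega_0(\lambda)(1+\lambda^2)^{-1}d\lambda<\infty$, and $0\le\omega_1\in L^1(\mathbf R)$.

Recall [5] that $G$ is not a function of its own past if and only if Krein's condition holds:
$$\int\frac{\log S(\lambda)}{1+\lambda^2}\,d\lambda>-\infty.\tag{1.3}$$
On bounded sets of frequencies, (1.2) and (1.3) ask exactly the same thing. They are equivalent whenever, for large $|\lambda|$, $\log S$ is Lipschitz or $S$ is monotone. (For decreasing $S$, take $\omega_0(\lambda)=\int_1^2\log^+(1/S(u\lambda))\,du$ at infinity.) Thus $S$ may have zeros of infinite order, or essential infimum $0$ on every interval, and $\nu$ may have a singular part.

The assumptions on the coefficients are as follows. For $\gamma>1/2$ they are those of [11], except that $\sigma^{-1}$ need not be bounded.

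**(H1)** The maps $f,\sigma$ are smooth and $\sigma,Df,D\sigma$ are bounded. If $\gamma\le1/2$, all derivatives of $\sigma$ are bounded.

**(H2)** The matrix $\sigma(x)$ is invertible for every $x$.

**(H3)** There are $c,C>0$ with $\langle f(x),x\rangle\le C-c|x|^2$.

**Theorem 1.1.** *Under* (N1), (N2) *and* (H1)–(H3), *equation* (1.1) *has one and only one adapted stationary solution.*

The second result shows that (1.3) is where uniqueness breaks down.

**Theorem 1.2.** *Let $G$ be a real centered Gaussian noise satisfying* (N1), *and consider*
$$d\theta_t=(c+\sin\theta_t)\,dt+dG_t,\qquad\theta_t\in\mathbf R/2\pi\mathbf Z.\tag{1.4}$$
*If* (1.2) *holds, there is exactly one adapted stationary solution for every $c\in\mathbf R$. If* (1.3) *fails, there are at least two for some $c\in\mathbf R$.*

Two questions are left open. We do not cover densities that satisfy (1.3) but violate (1.2) through deep dips at arbitrarily high frequencies. Also, the necessity of (1.3) is proved on the circle, and not within the class (H1)–(H3).

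**Remark 1.3.** Theorem 1.1 is out of reach of the strong Feller property and of coalescent couplings. Take $Z=0$ and $\nu(d\lambda)=e^{-|\lambda|^{-1/2}}(1+\lambda^2)^{-1}d\lambda$. No nonzero compactly supported $u$ has $\int|\hat u|^2/S<\infty$, because $\hat u$ is entire. Hence the increments of $G$ outside $[0,t]$ determine those inside. The past of the noise and the solution after time $t$ therefore determine $x_0$. For almost every past, the laws on $[t,\infty)$ of solutions started at two different points are thus mutually singular.

The proof takes two stationary solutions $x,y$ with the same noise and alters the noise near one time so that $x$ switches to $y$. This alteration has infinite Cameron–Martin norm in general. We compensate for it by small alterations at many other times, each of which has no lasting effect on $x$ or $y$. An entropy estimate shows that the total cost stays bounded for most switching times. Switching between two lifts of a process is an idea from symbolic dynamics [18], and the reweighting used below is in the spirit of the barrier method of [2].

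Section 2 collects some tools. Section 3 proves the abstract switching result. Section 4 brings (1.1) into that framework and proves existence. Section 5 contains the control argument and the proof of uniqueness. The second half of Theorem 1.2 is proved in the Appendix.

## 2. Preliminaries

For $L\ge1$, let $\mathcal W$ be the closure of the smooth paths on $[0,L]$ in the $\gamma$-Hölder rough path metric. It is a Polish space, and $\|g\|$ denotes the homogeneous norm. Fix $p<\infty$ with $1-1/p>\max(\gamma,1-\gamma)$. For $u\in L^p=L^p(0,L;\mathbf R^d)$, write $g\oplus u$ for the translate of $g$ by $\int_0^\cdot u$. This is a continuous action of $L^p$ on $\mathcal W$.

Let $\Phi(x,g)$ be the value at time $L$ of the solution started at $x$ and driven by $g$; explosion is excluded in Lemma 4.3. For smooth $\varphi_1,\dots,\varphi_n$ and $z\in\mathbf R^n$, set
$$\Phi(x,g,z)=\Phi(x,g\oplus z\cdot\varphi),\qquad z\cdot\varphi=\textstyle\sum_i z^i\varphi_i.\tag{2.1}$$
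We use the following standard facts [7, Chapters 9–12]. Solutions are unique in both time directions, depend continuously on $(x,g)$, and obey the chain rule. The map (2.1) is smooth in $z$, with jointly continuous derivatives. The derivative of $\Phi(x,\cdot)$ in the direction $u$ is
$$\int_0^LJ_{t,L}\,\sigma(x_t)\,u_t\,dt,\tag{2.2}$$
where $J$ is the Jacobian of the flow.

**Lemma 2.1.** *Every orbit $g\oplus L^p$ is dense in $\mathcal W$.*

*Proof.* By the theorems of Chow and Sard, there is a piecewise linear path at which the signature of step $\lfloor1/\gamma\rfloor$, as a function of the slopes, is a submersion onto the free nilpotent group. Following this path by its reversal gives such a path with trivial signature. By the implicit function theorem, for every small $g$ on $[0,1]$ there is $u$ with $|u|\le C$ such that $g\oplus u$ has trivial increment over $[0,1]$. After dilation and time rescaling, the increment of any $g$ over any interval can be made trivial, with $\|g\oplus u\|\le C\|g\|$ on that interval.

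Do this on each interval of a fine partition. The resulting norm on $[0,L]$ is at most a constant times the largest local norm of $g$, which tends to $0$ with the mesh. So the closure of the orbit contains $0$, and hence all smooth paths. ∎

Next, let $\varrho:[-\pi,\pi]\to(0,1]$ be even with $\log\varrho$ integrable. By Szegő's theorem [8], a centered stationary Gaussian sequence in $\mathbf R^n$ with i.i.d. components of spectral density $\varrho$ has the form
$$z_j=\sum_{i\ge0}\kappa_i\zeta_{j-i},\qquad\log\kappa_0^2=\int\log\varrho\,\frac{d\theta}{2\pi},\tag{2.3}$$
with independent standard normal $\zeta_j$. Let $K$ be the lower triangular matrix $(\kappa_{i-j}I_n)_{0\le j\le i<T}$, and put
$$\varepsilon_T(\delta)=T^{-1}\log\det\big(I+\delta(KK^*)^{-1}\big).$$

**Lemma 2.2.** *One has $\lim_{\delta\to0}\limsup_{T\to\infty}\varepsilon_T(\delta)=0$.*

*Proof.* The matrix $KK^*$ is at most the covariance of $(z_j)_{0\le j<T}$, and $\det K=\kappa_0^{nT}$. Szegő's first limit theorem [8] gives $\limsup_T\varepsilon_T(\delta)\le n\int\log(1+\delta/\varrho)\,d\theta/2\pi$. Now use dominated convergence. ∎

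Finally, we need to observe a real number with increasing precision while keeping a smooth likelihood. Let $N$ be the fivefold convolution of $\mathbf 1_{[0,1]}$. It satisfies $\sum_iN(t-i)=1$ and $N(t)=\sum_kc_kN(2t-k)$, where $c_k=\binom5k/16$ and $\sum_ic_{k-2i}=1$. Given $t$ and $l_0$, there are therefore random integers $(I_l)_{l\ge l_0}$ with
$$\mathbf P(I_{l_0}=i_{l_0},\dots,I_l=i_l)=N(2^lt-i_l)\prod_{m=l_0}^{l-1}c_{i_{m+1}-2i_m},\tag{2.4}$$
and $\mathbf P(I_l=i)=N(2^lt-i)$. We call the interval $2^{-l}(I_l,I_l+5)$ the *reading* of $t$ at level $l$. Since $N$ vanishes to fourth order at $0$ and $5$, the distance $\rho_l$ from $t$ to the ends of this interval satisfies
$$\mathbf E\rho_l^{-4}\le C2^{4l}.\tag{2.5}$$

## 3. An abstract switching result

In this section, $\mathcal X,\mathcal E$ are Polish spaces and $\Phi:\mathcal X\times\mathcal E\times\mathbf R^n\to\mathcal X$ is any continuous map. For $w=(x,y,e)$, write $\hat\Phi(w,z)=(\Phi(x,e,z),\Phi(y,e,z))$. Points of $[-1,1]^n$ are written $(t,u)$ with $t$ scalar.

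**Definition 3.1.** A *frame* at $w$ is a family $H_*,H_0,\dots,H_m$, $m\ge1$, of $C^3$ embeddings $[-1,1]^n\to\mathbf R^n$ with the following properties. The images of $H_0,\dots,H_m$ are disjoint, the vectors $\partial_tH_\alpha(0)$, $1\le\alpha\le m$, form a basis of a subspace $V$, and:

(i) for $\alpha\ge1$, $\partial_tH_\alpha$ takes values in $V$ and $\hat\Phi(w,H_\alpha(t,u))$ does not depend on $t$;

(ii) $H_*-H_0$ takes values in $V$ and $\Phi(x,e,H_*)=\Phi(y,e,H_0)$.

In words, $x$ can be switched to $y$ by a change of the noise lying in the span of changes that affect neither.

**Theorem 3.2.** *Let $(x_j,y_j,e_j,\zeta_j)_{j\in\mathbf Z}$ be stationary, with $\zeta_j$ standard normal and independent of*
$$\mathcal F_j=\sigma\big((e_i)_{i\in\mathbf Z},(x_i,y_i)_{i\le j},(\zeta_i)_{i<j}\big).$$
*Let $z$ be given by* (2.3) *and $w_j=(x_j,y_j,e_j)$. Assume that $(x_{j+1},y_{j+1})=\hat\Phi(w_j,z_j)$ and that $w_0$ has a frame with positive probability. Let $\Theta$ be continuous with values in $[0,1]$, and let $a<b$. Then it is impossible that, almost surely,*
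$$\lim_T\frac1T\sum_{j=0}^{T-1}\Theta(y_j,e_j,z_j)<a<b<\lim_T\frac1T\sum_{j=0}^{T-1}\Theta(x_j,e_j,z_j).\tag{3.1}$$

We prepare the proof with three lemmas. The pairs consisting of a point $w$ and a frame at $w$ form a Borel set. The Jankov–von Neumann and Lusin theorems [14] thus give a compact set $\mathcal K$ with $\mathbf P(w_0\in\mathcal K)>0$ on which frames can be chosen continuously, with fixed $m$. Constants may depend on this choice, but never on $T$.

Fix an even $T$ and $\delta=2^{-l_0}\le1/16$. Given $\mathcal F_0$, the vector $z=(z_j)_{0\le j<T}$ has a density
$$\mathfrak g(z)\propto\exp\big(-|K^{-1}(z-\bar z)|^2/2\big),\qquad K^{-1}(z-\bar z)=\zeta=(\zeta_j)_{0\le j<T}.$$

Call a site $j\in[0,T)$ *good* if $w_j\in\mathcal K$. At a good site we use the frame at $w_j$, and $\Pi_j$ is the orthogonal projection onto its space $V$. Elsewhere $\Pi_j=0$. A good site is a *switching site* if $z_j$ is in the image of $H_0$.

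If instead $z_j=H_{\alpha_j}(t_j,u_j)$ with $\alpha_j\ge1$, we take readings of $t_j$, conditionally independently for different $j$. Such a site is *active* if its reading at level $l_0$ lies in $[-1,1]$. This is automatic when $|t_j|\le1/2$. At active sites, put $h_j(t)=H_{\alpha_j}(t,u_j)$.

Given weights $s_j\in(0,\delta^4]$, define levels $l_j$ by $2^{-4l_j}\le s_j<2^{4-4l_j}$. At an active site, let $\hat t_j$ be the midpoint of the reading at level $l_j$, and let $\ell_j=h_j'(\hat t_j)$. Points of that reading are within $3s_j^{1/4}$ of $\hat t_j$. At other sites, let $\ell_j=0$. We seek weights such that
$$\sum_js_j^{5/4}|\Pi_j\psi_j|^2\le|K^*\psi|^2+\sum_js_j\langle\ell_j,\psi_j\rangle^2\qquad\text{for all }\psi\in\mathbf R^{nT}.\tag{3.2}$$

Start from $s_j=\delta^4$. As long as (3.2) fails, perform the following round. Take the first violating vector in a fixed dense sequence, and normalize it so that $\max_js_j|\Pi_j\psi_j|^2=1$. Increase every $1/s_j$ by $|\Pi_j\psi_j|^2$, and update $l_j$ and $\ell_j$. A superscript $r$ marks the quantities with which round $r$ begins.

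**Lemma 3.3.** *The procedure stops, and*
$$\sum_r\Big(|K^*\psi^r|^2+\sum_js^r_j\langle\ell^r_j,\psi^r_j\rangle^2\Big)\le\sum_{r,j}(s_j^r)^{5/4}|\Pi_j\psi^r_j|^2\le8\delta T.\tag{3.3}$$

*Proof.* A round replaces $s_j$ by $s_j/(1+v)$, where $v=s_j|\Pi_j\psi_j|^2\le1$. Since $1-(1+v)^{-1/4}\ge v/8$, it decreases $s_j^{1/4}$ by at least $s_j^{5/4}|\Pi_j\psi_j|^2/8$. This proves (3.3). As $|\psi^r|\ge1$ and $K$ is invertible, there are finitely many rounds. ∎

From now on $s_j,l_j,\hat t_j,\ell_j$ denote the final values. The *cell* $\mathfrak c$ consists of the $\mathcal F_0$-data, the set of active sites, the $z_j$ at inactive sites and, at active sites, $\alpha_j$, $u_j$ and the readings up to level $l_j$. By Definition 3.1(i), the cell determines every $w_j$, and hence the whole run of the procedure. Within a cell, $z=h(t)$ is a function of $t=(t_j)_{j\text{ active}}$.

Given $\mathcal F_0$, there is a measure $\mu$ on cells such that, for measurable $F\ge0$,
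$$\int\mathbf E[F(z,\mathfrak c)\mid z]\,dz=\int\mu(d\mathfrak c)\int F(h(t),\mathfrak c)\,\pi(t)\,dt,\tag{3.4}$$
where
$$\pi(t)=\prod_{j\text{ active}}|\det DH_{\alpha_j}(t_j,u_j)|\;N(2^{l_j}t_j-I_{j,l_j}).$$
Indeed, the procedure uses only readings that it has requested. It therefore ends in a given cell exactly when the data of that cell occur, and the probability of the readings is given by (2.4). Substitute $z_j=H_{\alpha_j}(t_j,u_j)$ successively at the active sites. Since no $w_i$ depends on $t$, Fubini's theorem gives (3.4).

The next lemma is the main estimate. Many small weights would let the vectors $\psi^r$ predict many of the $z_j$, whereas (3.3) allows them to carry very little information.

**Lemma 3.4.** *One has $\lim_{\delta\to0}\limsup_{T\to\infty}T^{-1}\mathbf E\,\#\{j:s_j<\delta^5\}=0$.*

*Proof.* Let $\mathcal G$ be generated by $\mathcal F_0$, $z$ and the readings. Put $X=\delta^2\sum_rg_r\psi^r$ and $Y=X+W$, where $g_r\in\mathbf R$ and $W\in\mathbf R^{nT}$ are standard normal and independent of everything else.

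At a good site, given $\mathcal G$, the vector $\Pi_jY_j$ is centered Gaussian with second moment at least $A_j:=\delta^4/s_j$. One of its coordinates has variance at least $A_j/n$, so
$$\mathbf P\big(|\Pi_jY_j|^2\le\delta^{1/2}A_j\mid\mathcal G\big)\le C\delta^{1/4}.\tag{3.5}$$
Let $D_j=\{|\Pi_jY_j|^2\ge\delta^{-1/2}\}$. Then $\mathbf P(s_j<\delta^5)\le\mathbf P(D_j)+C\delta^{1/4}$, and it remains to bound $\sum_j\mathbf P(D_j)$.

Let $M_j$ be the event that $j$ is good, that $z_j=H_\alpha(t,u)$ for some $\alpha\ge1$ and $|t|\le1/2$, and that $|\langle\partial_tH_\alpha(t,u),Y_j\rangle|\ge c_1|\Pi_jY_j|$. The vectors $\partial_tH_\alpha(0)$ span $V$. By compactness, we can choose $c_1>0$ so that, for all $w_j\in\mathcal K$ and all $Y_j$, the set of such $z_j$ has volume at least $c_1$. This set lies in a fixed ball.

We first bound $\mathbf P(D_j\cap M_j)$ from above. At active sites, put $q_j=s_j\sum_r\langle h_j'(t_j),\psi_j^r\rangle^2$. The vector $h_j'(t_j)-\ell_j^r$ lies in $V$ and has norm at most $C(s_j^r)^{1/4}$, so (3.3) gives $\sum_jq_j\le C\delta T$. Given $\mathcal G$, the variance of $\langle h_j'(t_j),Y_j\rangle$ is at most $C+A_jq_j$. On $D_j\cap M_j$, outside the event in (3.5), its square is at least $c_1^2\max(\delta^{-1/2},\delta^{1/2}A_j)$. Chebyshev's inequality yields
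$$\sum_j\mathbf P(D_j\cap M_j)\le C\delta^{1/4}T+C\delta^{-1/2}\,\mathbf E\sum_jq_j\le C\delta^{1/4}T.\tag{3.6}$$

For a lower bound, let $P=KK^*(KK^*+\delta)^{-1}$, so that $P\le I$ and $P\le KK^*/\delta$. The mutual information $I(Y;X)$ is at most the mean relative entropy of $\mathcal N(X,I)$ with respect to $\mathcal N(0,P^{-1})$. Hence, by (3.3),
$$2I(Y;X)\le\mathbf E\langle X,PX\rangle+\operatorname{tr}(P-I)-\log\det P\le\big(8\delta^4+\varepsilon_T(\delta)\big)T.$$
By the chain rule and data processing, the numbers $\iota_j=I(Y;z_j\mid\mathcal F_j)$ have sum at most $I(Y;X)$.

Given $\mathcal F_j$, the law of $z_j$ is $\mathcal N(m_j,\kappa_0^2I)$, where $(m_j)$ is stationary. The event $D_j$ depends only on $\mathcal F_j$ and $Y$. Pinsker's inequality and the choice of $c_1$ therefore give, for each $R$, a constant $c_R>0$ with
$$\mathbf P(D_j\cap M_j)\ge c_R\,\mathbf P(D_j,\ |m_j|\le R)-\sqrt{\iota_j}.$$
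Together with (3.6), this shows that
$$\frac1T\sum_j\mathbf P(D_j)\le\mathbf P(|m_0|>R)+c_R^{-1}\Big(C\delta^{1/4}+\sqrt{8\delta^4+\varepsilon_T(\delta)}\Big).$$
Let $T\to\infty$, then $\delta\to0$ using Lemma 2.2, and then $R\to\infty$. ∎

Introduce coordinates $\tau$ on a cell by $t_j=\hat t_j+s_j^{1/2}\tau_j$, and regard $h$ and $\pi$ as functions of $\tau$. Put $(\mathcal L\tau)_j=s_j^{1/2}\tau_j\ell_j$ and $D=\operatorname{diag}(s_j^{5/8}\Pi_j)$. Taylor's formula gives
$$h(\tau)=h(0)+\mathcal L\tau+D\,r(\tau),\qquad r(\tau)_j=r_j(\tau_j).\tag{3.7}$$
Here $r_j=0$ at inactive sites. At active sites, the first three derivatives of $r_j$ are bounded by $Cs_j^{1/8}\le C\delta^{1/2}$ on the reading. Extend $r_j$ to $\mathbf R$ with bounds of the same order, and extend $h$ by (3.7).

Let $p_0>0$ be the probability that a given site is a switching site. Let $\mathcal I$ be the set of switching sites $k<T/2$ with $s_k\ge\delta^5$. We now fix $\delta$ so small that the three derivatives of every $r_j$ are bounded by $1/4$ and that $\mathbf E|\mathcal I|\ge p_0T/5$ for large $T$. Then
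$$\mathbf P(|\mathcal I|\ge p_0T/10)\ge p_0/10.\tag{3.8}$$
Constants may henceforth depend on $\delta$.

Inequality (3.2) says that $D^2\le\Sigma:=KK^*+\mathcal L\mathcal L^*$. Thus $\mathcal A=K^*\Sigma^{-1}D$ and $\mathcal B=\mathcal L^*\Sigma^{-1}D$ are contractions, and
$$D=K\mathcal A+\mathcal L\mathcal B.\tag{3.9}$$
For a switching site $k$, let $b^k\in\mathbf R^{nT}$ have $k$th block $H_*H_0^{-1}(z_k)-z_k$ and all other blocks zero. For a finite family of vectors $(a^k)$, write
$$[a]=\sup_{|g|=1}\sum_k\langle g,a^k\rangle^2.$$

**Lemma 3.5.** *For $\eta\in(0,1)$ and $k\in\mathcal I$, one can write $b^k=Ku^k+\mathcal Lv^k$, where $u^k,v^k$ depend only on the cell and*
$$[u]\le C/\eta,\qquad[v]\le C,\qquad\sum_k|v^k|^2\le C\varepsilon_T(\eta)T,$$
*with $C$ independent of $\eta$.*

*Proof.* By Definition 3.1(ii), $b^k=D\beta^k$, where the $\beta^k$ are orthogonal and bounded. Put
$$R=\eta^{-1}KK^*+D^2,\qquad\mathcal A'=\eta^{-1}K^*R^{-1}D,\qquad\mathcal B'=DR^{-1}D.$$
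Then $D=K\mathcal A'+D\mathcal B'$, $\|\mathcal A'\|\le\eta^{-1/2}$ and $0\le\mathcal B'\le I$. Since $D^2\le I$,
$$\|\mathcal B'\|_{\rm HS}^2\le\operatorname{tr}\mathcal B'=\operatorname{tr}(I-\eta^{-1}R^{-1}KK^*)\le\operatorname{tr}\,\eta(KK^*+\eta)^{-1}\le\varepsilon_T(\eta)T.$$
In view of (3.9), take $u^k=(\mathcal A'+\mathcal A\mathcal B')\beta^k$ and $v^k=\mathcal B\mathcal B'\beta^k$. ∎

*Proof of Theorem 3.2.* Assume (3.1). Let $B_T$ be the event that the average of $\Theta(x_j,e_j,z_j)$ over $T/2\le j<T$ is at most $b$. Then $\mathbf P(B_T)\to0$. We shall bound $\mathbf P(B_T)$ from below. Given $\mathcal F_0$, we regard $B_T$ as a set of vectors $z$.

*Step 1: a change of variables.* The map $\Xi=\mathrm{id}+\mathcal Br$ is a diffeomorphism with $2$-Lipschitz inverse. For $k\in\mathcal I$, put
$$\tau^k=\Xi^{-1}(\Xi(\tau)-v^k),\qquad\Delta^k=\tau^k-\tau,\qquad z^k=h(\tau^k)+b^k.$$
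Then $|\Delta^k|\le2|v^k|$. By (3.7), (3.9) and Lemma 3.5,
$$z^k=z+Ka^k,\qquad a^k=u^k+\mathcal A\big(r(\tau^k)-r(\tau)\big).\tag{3.10}$$
On the set where $k$ is a switching site, the map $z\mapsto z+b^k$ changes only $z_k$, injectively and with Jacobian bounded below. Use this substitution, then (3.4), and then the substitution $\tau\mapsto\tau^k$ in each cell. For every $k<T/2$ we obtain
$$\mathbf P(B_T)\ge c\,\mathbf E\big[\mathbf 1_{k\in\mathcal I}\,\mathbf 1_{B_T}(z^k)\,R_k\big],\qquad R_k=\frac{\mathfrak g(z^k)}{\mathfrak g(z)}\,\frac{\pi(\tau^k)}{\pi(\tau)}\,\frac{\det D\Xi(\tau)}{\det D\Xi(\tau^k)}.\tag{3.11}$$

*Step 2: the displacements.* Let $d_j$ be the minimum of $1$ and the distance from $\tau_j$ to the ends of its reading, in the coordinate $\tau_j$. Since $s_j^{1/2}\le2^{2-2l_j}$, summing (2.5) over all levels gives
$$\mathbf E[d_j^{-4};\,j\text{ active}]\le1+C\sum_l2^{-8l}2^{4l}\le C.$$
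By (3.1) and (3.8), for large $T$ there is thus an event $\Omega_T$ of probability at least $p_0/20$ on which
$$|\mathcal I|\ge p_0T/10,\qquad|\zeta|^2+\sum_jd_j^{-4}\le CT,$$
and the average of $\Theta(y_j,e_j,z_j)$ over $T/2\le j<T$ is at most $a$. We work on $\Omega_T$.

Discard the indices $k$ with $|v^k|>1/2$. There are at most $C\varepsilon_T(\eta)T$ of them, and the others have $|\Delta^k|\le1$. Write $r(\tau^k)-r(\tau)=r'(\tau)\Delta^k+Q^k$, so that $|Q^k_j|\le(\Delta_j^k)^2/4$. By Cauchy–Schwarz,
$$\langle g,Q^k\rangle^2\le\frac1{16}\sum_j|g_j|^2(\Delta_j^k)^2,$$
and hence $[Q]\le[\Delta]/16$. With $M=D\Xi(\tau)^{-1}$, which has norm at most $2$, we have $\Delta^k=-Mv^k-M\mathcal BQ^k$. Therefore $[\Delta]\le8[v]+[\Delta]/2$. It follows that
$$[\Delta]+[Q]\le C,\qquad[a]\le C/\eta.\tag{3.12}$$

The numbers $\sum_k(\Delta_j^k)^2$ are bounded by $C$, and their sum over $j$ is at most $C\varepsilon_T(\eta)T$. By Cauchy–Schwarz again,
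$$\sum_k\sum_j(\Delta_j^k/d_j)^2\le CT\sqrt{\varepsilon_T(\eta)}.$$
Using Lemma 2.2, fix $\eta$ so that, for large $T$, at least $p_0T/20$ indices remain and satisfy
$$\sum_j(\Delta_j^k/d_j)^2\le1/4.\tag{3.13}$$

*Step 3: the switch.* Under (3.13), each $\tau_j^k$ stays in its reading. By Definition 3.1, the trajectory from $x_0$ driven by $z^k$ equals $x_j$ for $j\le k$ and $y_j$ for $j>k$. Moreover $\sum_{j>k}|z^k_j-z_j|^2\le C$. These changes occur only at active sites, where all arguments of $\Theta$ lie in a fixed compact set. They alter the average of $\Theta$ by $o(1)$, uniformly. Thus $z^k\in B_T$ for large $T$.

*Step 4: the cost.* We estimate the three factors of $R_k$ under (3.13). By (3.10), the logarithm of the first is $-\langle\zeta,a^k\rangle-|a^k|^2/2$, and $|a^k|^2\le[a]$.

The first two derivatives of $\log N$ are bounded by constants times the first two inverse powers of the distance to $\{0,5\}$. So the logarithm of the second factor is $\langle g^{(1)},\Delta^k\rangle+O(1)$, with $|g^{(1)}_j|\le C/d_j$.

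The third factor is $1/\det(I+U)$, where $U=M\mathcal B(r'(\tau^k)-r'(\tau))$ has Hilbert–Schmidt norm at most $1/2$. Its logarithm is
$$-\operatorname{tr}U+O(1)=\langle g^{(2)},\Delta^k\rangle+O(1),\qquad|g^{(2)}_j|\le1.$$

The vectors $\zeta,g^{(1)},g^{(2)}$ do not depend on $k$ and have squared norms at most $CT$. By (3.12), the squares of all these linear terms, summed over $k$, are at most $CT/\eta$. Hence, on $\Omega_T$, at least $p_0T/40$ indices satisfy both $z^k\in B_T$ and $R_k\ge c$, with $c>0$ independent of $T$. Averaging (3.11) over $k$ gives $\liminf\mathbf P(B_T)>0$, a contradiction. ∎

## 4. Construction of the discrete system

### 4.1. Splitting the noise

We extract from $G$ a Gaussian sequence that acts through functions of compact support. We may assume that $\omega_0$ is even. Let $\mathcal U$ be the space of $\varphi\in C_c^\infty((0,L);\mathbf R^d)$ such that
$$|\hat\varphi(\lambda)|\le C_\varphi\,e^{-\omega_0(\lambda)}/(1+|\lambda|).$$
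The Beurling–Malliavin multiplier theorem [3, 15] states that, for $\omega_0$ as in (N2), every interval supports a nonzero $\chi\in L^2$ with $|\hat\chi|\le e^{-\omega_0}$.

**Lemma 4.1.** *The space $\mathcal U$ is dense in $L^p$.*

*Proof.* Let $\psi$ in the dual space annihilate $\mathcal U$, and let $t_0\in(0,L)$. After mollification and translation, we may take $\chi$ smooth and supported in $(0,L)$, with $\chi(t_0)\ne0$ and $|\hat\chi|\le Ce^{-\omega_0}/(1+|\lambda|)$. Since $\omega_0$ is even and Lipschitz, the real and imaginary parts of $e^{iat}\chi(t)v$ belong to $\mathcal U$ for all $a\in\mathbf R$ and $v\in\mathbf R^d$. Thus $\chi\psi=0$, and $\psi$ vanishes near $t_0$. ∎

**Lemma 4.2.** *Let $\varphi_1,\dots,\varphi_n\in\mathcal U$. There is $\varrho$ as in Section 2 such that $\xi$ can be realized as*
$$\xi_t=\xi'_t+\int_0^t\sum_jz_j\cdot\varphi(s-jL)\,ds.$$
*Here $z$ is given by* (2.3), *and $\xi'$ is independent of $\zeta$ and has increments that are stationary under shifts by $L$.*

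*Proof.* Put $\lambda_m=(\theta+2\pi m)/L$ and
$$W(\theta)=\sum_{i,m}|\hat\varphi_i(\lambda_m)|^2/S(\lambda_m),\qquad\varrho=1/(1+W).$$
By (1.2),
$$\log(1+W)\le\sum_m\Big(\omega_1(\lambda_m)+\log\Big(1+\frac C{1+\lambda_m^2}\Big)\Big),$$
which is integrable in $\theta$.

Pair $\sum_jz_j\cdot\varphi(\cdot-jL)$ with a test function $\chi$. By Poisson summation and Cauchy–Schwarz, the result has variance
$$\sum_i\int\varrho\,\Big|\frac1L\sum_m\hat\chi(\lambda_m)\cdot\overline{\hat\varphi_i(\lambda_m)}\Big|^2\frac{d\theta}{2\pi}\le\int|\hat\chi|^2S\,d\lambda\le\operatorname{Var}\int\chi\,dG.$$
The difference of the two covariances is therefore a covariance, invariant under shifts by $L$. Let $\xi'$ be the sum of $Z$ and an independent Gaussian process with that covariance. ∎

### 4.2. Existence of an adapted stationary solution

The argument is the usual one, as in [11]. The flow decomposition in the rough case is that of [19].

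**Lemma 4.3.** *Solutions do not explode, and $|x_1|\le\vartheta|x_0|+C(1+\|g\|)^{1/\gamma}$ for some $\vartheta<1$.*

*Proof.* Let $\epsilon$ be small. We claim that, if $h$ and $\|g\|h^\gamma$ are small enough in terms of $\epsilon$, the solution extends over $[s,s+h]$ and
$$|x_{s+h}-x_s-hf(x_s)|\le C\epsilon(1+h|x_s|).\tag{4.1}$$

For $\gamma>1/2$, let $m$ be $h^\gamma$ times the Hölder seminorm of $x$ on this interval, up to any time before explosion. Young's inequality bounds the contribution of the noise to $m$ by $C\epsilon(1+m)$. Hence $m\le Ch(1+|x_s|+m)+C\epsilon(1+m)$. This gives $m\le C(1+h|x_s|)$, and then (4.1).

For $\gamma\le1/2$, the flow $\chi_t$ of the driftless equation from time $s$ is uniformly $\epsilon$-close to the identity in $C^1$. Then $y_t=\chi_t^{-1}(x_t)$ solves $\dot y=f(y)+O(\epsilon(1+|y|))$, which again gives (4.1).

By (H1) and (H3), $|x+hf(x)|\le(1-c'h)|x|+C$ for small $h$. Choose $\epsilon$ small and iterate (4.1) over $O((1+\|g\|)^{1/\gamma})$ equal steps. ∎

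**Proposition 4.4.** *There is an adapted stationary solution.*

*Proof.* Start at the origin at an independent time uniform in $[-T,0]$. By (N1), the series $\sum_j\vartheta^j(1+\|\boldsymbol\xi\|_{\gamma,[-j-1,-j]})^{1/\gamma}$ converges almost surely. Lemma 4.3 thus shows that the laws of $(x_0,\boldsymbol\xi)$ are tight. Any limit as $T\to\infty$ is invariant under the continuous skew-product flow, and so defines a stationary solution.

Adaptedness means that $\mathbf E[\chi(x_0)U(\xi)]=0$ for bounded continuous $\chi$ and bounded $U$ with $\mathbf E[U\mid\mathcal P]=0$. This passes to the limit, since the law of $\xi$ is fixed and $U$ can be approximated in $L^1$ by continuous functions. ∎

## 5. Uniqueness of the stationary solution

It remains to construct frames. There is an obstruction: a linear functional of the noise may be determined by the endpoints of the solution, as happens for linear equations. We first describe such functionals and show that dissipativity makes them harmless.

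Let $\mathcal H$ be the space of smooth $F:\mathbf R^d\to\mathbf R$ such that $F(0)=0$ and $\sigma^T\nabla F$ is constant. Its dimension is at most $d$. Each $F\in\mathcal H$ changes at a constant rate along the flow of $\sigma v$, $v\in\mathbf R^d$, so nonzero elements are unbounded. There is consequently a largest subspace $\mathcal H_1$ carrying a linear map $A:\mathcal H_1\to\mathcal H_1$ for which $f\cdot\nabla F-AF$ is bounded, and $A$ is unique. With $\operatorname{osc}=\sup-\inf$, set
$$q(F)=\operatorname{osc}(f\cdot\nabla F-AF),\qquad\mathcal H_0=\{F\in\mathcal H_1:q(e^{tA}F)=0\text{ for all }t\}.$$
Call $x,y$ *compatible* if $F(x)=F(y)$ for all $F\in\mathcal H_0$.

Let $\Psi_0$ be the space of functions $\psi_t=\sigma^T\nabla F_t$ with $F_t=e^{-tA}F$ and $F\in\mathcal H_0$. For these, $\partial_tF_t+f\cdot\nabla F_t$ depends on $t$ only. The chain rule gives a constant $c_{F,L}$ with
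$$\int_0^L\psi\cdot dg=F_L(\Phi(x,g))-F(x)+c_{F,L}\qquad\text{for all }x,g.\tag{5.1}$$

**Lemma 5.1.** *One has $e^{tA}\to0$ as $t\to\infty$. Two jointly stationary solutions with the same noise are almost surely compatible at time $0$.*

*Proof.* Suppose that $F$ is a complex eigenvector of $A$ whose eigenvalue has nonnegative real part. Along $\dot x=f(x)$, the modulus $|F|$ then decreases at a bounded rate, if at all. Following the flow of a suitable $\sigma v$, we find for every $R$ a point with $|F|=R$ and norm at most $CR$. By (H3), its orbit under $f$ reaches a fixed ball in time $O(\log R)$. This is impossible for large $R$.

For $F\in\mathcal H_0$, (5.1) gives
$$F(x_t)-F(y_t)=(e^{tA}F)(x_0)-(e^{tA}F)(y_0)\to0.$$
The left-hand side is stationary, so it vanishes. ∎

Let $\mathcal C_x$ be the set of smooth paths $c:[0,L]\to\mathbf R^d$ from $x$ to $0$. The path $c$ is produced by the control $U(c)=\sigma^{-1}(c)(\dot c-f(c))$. Put $a_\psi(c)=\int_0^L\psi\cdot U(c)\,dt$.

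**Lemma 5.2.** *Let $x,y$ be compatible and let $L$ be large enough, depending on $x,y$. If $\psi$ is smooth and $\sup_{\mathcal C_x}a_\psi\le\inf_{\mathcal C_y}a_\psi$, then $\psi\in\Psi_0$.*

*Proof.* Fix $t\in(0,L)$ and a smooth loop. Take a path of $\mathcal C_x$ resting at the base point of the loop near time $t$, and insert $k\in\mathbf Z$ turns of the loop in an interval shrinking to $t$. In the limit, $a_\psi$ changes by $k\oint\psi_t\cdot\sigma^{-1}(c)\,dc$. Since $a_\psi$ is bounded above, this integral vanishes. Hence $\psi_t=\sigma^T\nabla F_t$ for a smooth curve $F_t$ in $\mathcal H$, and
$$a_\psi(c)=-F_0(c_0)-\int_0^LR_t(c_t)\,dt,\qquad R_t=\partial_tF_t+f\cdot\nabla F_t.$$
Paths with fixed ends approximate any step function boundedly and in measure. The hypothesis therefore becomes
$$\int_0^L\operatorname{osc}R_t\,dt\le F_0(x)-F_0(y).\tag{5.2}$$

Boundedness of $R_t$ is a linear condition on $(F_t,\partial_tF_t)\in\mathcal H^2$. It holds for almost every $t$, hence for all $t$. The span of the $F_t$ contains the $\partial_tF_t$, so it lies in $\mathcal H_1$, and $F_t=e^{-tA}F_0$.

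The seminorm $|F|_*=\int_0^1q(e^{-tA}F)\,dt$ has kernel $\mathcal H_0$, which is invariant under $A$. By (5.2) and compatibility,
$$|F_{L-1}|_*\le C_{x,y}|F_0|_*=C_{x,y}\,|e^{(L-1)A}F_{L-1}|_*.$$
For large $L$, Lemma 5.1 forces $|F_{L-1}|_*=0$. ∎

Fix compatible $x,y$, and $L$ such that Lemma 5.2 applies to $(x,y)$, $(x,x)$ and $(y,y)$. Let $\Psi\supset\Psi_0$ be a finite-dimensional space of smooth functions. Define $\Lambda g\in\Psi^*$ by $\Lambda g(\psi)=\int\psi\cdot dg$, identify a control with its primitive, and put
$$E_x(g)=(\Phi(x,g),\Lambda g).$$
The relations (5.1) define a submanifold $\mathcal M\subset\mathbf R^d\times\Psi^*$, which is an affine bundle over $\mathbf R^d$. By compatibility, both $E_x$ and $E_y$ take values in $\mathcal M$.

**Lemma 5.3.** *There are smooth controls $u_x,u_y$ with $E_x(u_x)=E_y(u_y)$, at which $E_x$ and $E_y$, respectively, are submersions to $\mathcal M$.*

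*Proof.* Let $\mathbb A$ be the fiber of $\mathcal M$ over $0$. By Lemma 5.2, each of $\Lambda U(\mathcal C_x)$ and $\Lambda U(\mathcal C_y)$ affinely spans $\mathbb A$, and no nonconstant affine function separates them. Their convex hulls therefore have a common interior point $a_0$.

We remove the convex hull by the classical device of chattering. Choose $c_0,\dots,c_k\in\mathcal C_x$, a small closed ball $B\subset\mathbb A$ of center $a_0$ and radius $\rho$, and positive weights $\pi_i(a)$, affine in $a\in B$, such that
$$\sum_i\pi_i(a)=1,\qquad\sum_i\pi_i(a)\,\Lambda U(c_i)=a.$$
Let $\Gamma(t,\theta)$ be the Lagrange polynomial in $\theta$ with $\Gamma(t,i)=c_i(t)$. Let $\theta_a$ be a fine mollification of the $1$-periodic step function taking the values $0,\dots,k$ on consecutive intervals of lengths $\pi_i(a)$. Put $c^a(t)=\Gamma(t,\theta_a(t/\epsilon))$. This path belongs to $\mathcal C_x$ and depends smoothly on $a$.

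Along it, $\psi\cdot U$ has the form $P(t,\theta)+\partial_\theta R(t,\theta)\,\dot\theta$, where
$$P(\cdot,\theta)=\psi\cdot U(\Gamma(\cdot,\theta)),\qquad R(t,\theta)=\int_0^\theta\psi_t\cdot\sigma^{-1}(\Gamma)\,\partial_\theta\Gamma.$$
Since $R$ vanishes at $t=0$ and $t=L$,
$$a_\psi(c^a)=\int_0^L(P-\partial_tR)(t,\theta_a(t/\epsilon))\,dt\ \longrightarrow\ \int_0^1a_\psi\big(\Gamma(\cdot,\theta_a(s))\big)\,ds$$
as $\epsilon\to0$, uniformly in $a$. We can thus arrange that $|\Lambda U(c^a)-a|\le\rho/4$ on $B$. By Brouwer's theorem, the image of the interior of $B$ contains a neighborhood of $a_0$.

Do the same for $y$, and use Sard's theorem to choose a common regular value near $a_0$. At the resulting controls, the ranges of the derivatives contain the tangent space of $\mathbb A$. They also project onto $\mathbf R^d$, by (2.2) and (H2). ∎

**Proposition 5.4.** *Let $x,y,L$ be as above, let $g\in\mathcal W$, and let $(\varphi_i)\subset\mathcal U$ be dense in $L^p$. For all large $n$, the point $(x,y,g)$ has a frame for the map* (2.1).

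*Proof.* For $g'\in\mathcal W$, let $\mathcal N(g')\subset C([0,L];\mathbf R^d)$ be the span of the rows of the kernels in (2.2), for both starting points $x$ and $y$. Its dimension is at most $2d$. The set $\mathcal O$ where this dimension is maximal is open, and $\mathcal N$ is continuous on $\mathcal O$. Put
$$\Psi=\bigcap_{g'\in\mathcal O}\mathcal N(g').$$
Since $\mathcal O$ contains a smooth path, $\Psi$ consists of smooth functions. Differentiating (5.1) shows that $\Psi\supset\Psi_0$. We take
$$V=\{z\in\mathbf R^n:\Lambda(z\cdot\varphi)=0\},$$
which is nonzero for $n>2d$.

The orbit $\mathcal D=g\oplus\operatorname{span}(\varphi_i)$ is dense by Lemma 2.1. Hence $\Psi$ is the intersection of finitely many spaces $\mathcal N(g_i)$ with $g_i\in\mathcal O\cap\mathcal D$. For large $n$, we have $g_i=g\oplus z_i\cdot\varphi$ with $z_i\in\mathbf R^n$, and pairing with $\varphi_1,\dots,\varphi_n$ is injective on $\sum_i\mathcal N(g_i)$. Then the kernels of $D_z\hat\Phi$ at the points $z_i$ have sum $V$. Near each $z_i$, the map $\hat\Phi$ has constant rank and the kernel of its derivative lies in $V$.

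Choose a basis of $V$ from these kernels. The constant rank theorem gives embeddings $H_1,\dots,H_m$ satisfying Definition 3.1(i).

Now apply Lemma 5.3 to $\Psi$. Finitely many directions $\varphi_i$ suffice to make the two maps submersions. By the density of $\mathcal D$ and the implicit function theorem, there are points of $\mathcal D$ near $u_x$ and $u_y$ where $E_x$ and $E_y$ still take the same value and are still submersions. For large $n$, these points correspond to some $z_x,z_y\in\mathbf R^n$. The normal form of a submersion gives a local diffeomorphism $\varsigma$ with $\varsigma(z_y)=z_x$ and
$$E_x(g\oplus\varsigma(z)\cdot\varphi)=E_y(g\oplus z\cdot\varphi).$$
Let $H_0$ parametrize a small cube about $z_y$, and let $H_*=\varsigma\circ H_0$. This gives (ii). Finally, move the centers of $H_1,\dots,H_m$ slightly and shrink all the charts to make their images disjoint. ∎

### 5.1. Proof of the main results

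*Proof of Theorem 1.1.* Existence is Proposition 4.4. Suppose that $(x,\xi)$ and $(y,\xi)$ are adapted stationary solutions with different laws. Realize $x$ and $y$ as conditionally independent given $\xi$.

There is a continuous $[0,1]$-valued function $\Theta_0$ of the solution and the noise on some interval $[0,t_0]$ whose mean is larger for $x$ than for $y$. By Birkhoff's theorem, there are $a'<b'$ and an invariant event $\Omega_0$ of positive probability on which its time average is below $a'$ for $y$ and above $b'$ for $x$. Forward and backward averages agree, so $\Omega_0$ is determined by the restriction of $(x,y,\xi)$ to negative times.

For each integer $L$, fix a dense sequence as in Proposition 5.4, using Lemma 4.1. By Lemma 5.1, Proposition 5.4 and countability, there are $L>3t_0/(b'-a')$ and $n$ such that $(x_0,y_0,\boldsymbol\xi|_{[0,L]})$ has a frame with positive probability on $\Omega_0$.

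Adjoin the variables $(\xi',\zeta)$ of Lemma 4.2, conditionally independently of $(x,y)$ given $\xi$. Let $e_j\in\mathcal W$ be the restriction of $\boldsymbol\xi$ to $[jL,(j+1)L]$, shifted to $[0,L]$ and translated by $-z_j\cdot\varphi$. By (N1) and continuity of translation, $e_j$ is the limit of the interpolations of $\xi'$ on that interval. It is thus a function of $\xi'$. Translating a frame by $z_0$ gives a frame at $(x_0,y_0,e_0)$.

Both solutions are adapted, and each is determined at negative times by its value at $0$ and the past noise. Their conditional law at negative times, given $(\xi',\zeta)$, is therefore measurable with respect to $\mathcal P\subset\sigma(\xi',(\zeta_i)_{i<0})$. Hence $\zeta_0$ is independent of the $\sigma$-field generated by $\xi'$, $(\zeta_i)_{i<0}$ and $(x_t,y_t)_{t\le0}$. That $\sigma$-field contains $\Omega_0$ up to a null set. Under $\mathbf P(\cdot\mid\Omega_0)$, the sequence $(x_{jL},y_{jL},e_j,\zeta_j)$ consequently satisfies the assumptions of Theorem 3.2.

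Let $\Theta(x,e,z)$ be $L^{-1}$ times the integral, over $t\in[0,L-t_0]$, of $\Theta_0$ evaluated on the time-$t$ shift of the noise $e\oplus z\cdot\varphi$ and of its solution from $x$. The averages of $\Theta$ differ from the time averages of $\Theta_0$ by at most $t_0/L<(b'-a')/3$. So (3.1) holds for some $a<b$, contradicting Theorem 3.2. ∎

*Proof of the first part of Theorem 1.2.* Existence follows as in Proposition 4.4, tightness being automatic. For uniqueness, lift (1.4) to $\mathbf R$. Then $\mathcal H=\mathcal H_1$ consists of the linear functions, $A=0$ and $\mathcal H_0=\{0\}$. All pairs are therefore compatible. In (5.2), $\psi$ is a constant and the inequality gives $2L|\psi|\le|\psi|\,|x-y|$. So Lemma 5.2 holds for large $L$.

Lemma 5.3 and Proposition 5.4 make no further use of (H3). The frames they provide descend to the circle, and the preceding proof applies. ∎

## Appendix

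We prove the second part of Theorem 1.2. It rests on the following fact, whose proof uses Herman's idea of complexifying a parameter [13].

**Proposition A.1.** *For every real Gaussian noise $G$ satisfying* (N1), *there is $c\in\mathbf R$ for which* (1.4) *has two stationary solutions with different laws.*

*Proof.* For $\operatorname{Im}c\ge0$, consider
$$dp=ip\,(c\,dt+dG)-\tfrac12q\,dt,\qquad dq=-\tfrac12p\,dt.$$
The derivative of $|q|^2-|p|^2$ is $2\operatorname{Im}c\,|p|^2$. Starting from $(p,q)=(0,1)$, we thus have $|q|\ge1$, and $w=p/q$ stays in the unit disk. Moreover,
$$dw=iw\,(c\,dt+dG)+\tfrac12(w^2-1)\,dt,\qquad d\log|q|=-\tfrac12\operatorname{Re}w\,dt.\tag{A.1}$$
The function $u_T(c)=T^{-1}\mathbf E\log|q_T|$ takes values in $[0,1/2]$. It is harmonic in the upper half-plane and continuous up to the boundary.

For $c=iy$,
$$w_t=-\frac12\int_0^te^{-y(t-s)+i(G_t-G_s)}(1-w_s^2)\,ds.$$
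Hence $|w|\le1/y$, and $-2y\,\mathbf E\operatorname{Re}w_t\to1$ as $y\to\infty$, uniformly in $t\ge1$. So $\liminf_Tu_T(iy)>0$ for large $y$.

For real $c$, the fundamental matrix lies in $U(1,1)$ and has norm comparable to $|q_T|$. Thus $u_T(c)\to\mathbf E\chi$, where $\chi\ge0$ is the top Lyapunov exponent. By the Poisson formula and dominated convergence, $\mathbf E\chi>0$ for some real $c$.

On the invariant event $\{\chi>0\}$, the two-sided Oseledets theorem [1] gives equivariant complex lines with exponents $\pm\chi$. Their vectors tend to $0$ as $t\to\mp\infty$, so the conserved quantity $|q|^2-|p|^2$ vanishes on them. Writing $p/q=e^{i\theta^\pm}$, we see from (A.1) that $\theta^\pm$ solve (1.4) and that the time averages of $\cos\theta^\pm$ are $\mp2\chi$. On $\{\chi=0\}$, let both $\theta^\pm$ equal one fixed stationary solution. The resulting stationary solutions have different values of $\mathbf E\cos\theta_0$. ∎

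If (1.3) fails, Krein's theorem [5] says that $G$ is measurable with respect to $\mathcal P$, up to null sets. Every stationary solution is then adapted, and Proposition A.1 completes the proof of Theorem 1.2.
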